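# Disorder Chaos in Random Matchings and Tours: Scaling Limits and Exact Results

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much the optimum of a mean-field matching or travelling salesman problem changes when the edge weights are slightly perturbed. The response is singular and universal. For general independent perturbations, and in every pseudo-dimension $d\ge1$, it is given to leading order by one nonlinear equation on the real line. In the random assignment problem, redrawing each weight with probability $p$ changes a fraction $\sim\pi\sqrt{3p/8}$ of the optimal edges, and relative errors of size $\eta$ change a fraction $\sim c\,\eta^{2/3}$. We also find the exact rate of correlation decay: the best estimate of the optimal assignment from neighborhoods of depth $r$ has mean squared error $\sim(3+\pi^2)/(6r)$. The theorems extend to the planted matching problem throughout its partial recovery phase.

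## 1 Introduction

Consider a complete graph with random edge weights, and let $H$ be its minimum-weight perfect matching or its shortest travelling salesman tour. Change the weights slightly, and let $H'$ be the new optimum. Our goal is to compute the fraction $|H\setminus H'|/|H|$ of edges that are lost.

In statistical physics this sensitivity is called *disorder chaos*. It is usually probed by adding a little noise to every weight or by redrawing a few weights [6]. In inference, the same question asks how accurately the data must be known in order to reproduce a maximum-likelihood estimate. In their study of the planted matching problem, Moharrami, Moore and Xu [14] ask how the minimum matching responds to small perturbations. They also point to correlation decay of the associated messages as a missing ingredient, and they leave open whether those messages are functions of the weights (*endogeny*).

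We treat three problems together: perfect matchings of $K_{n,n}$ (the *assignment problem*), perfect matchings of $K_n$ for even $n$, and Hamilton cycles of $K_n$. Let $k$ be the degree of a feasible solution, so $k=1$ for matchings and $k=2$ for tours. Fix a real number $d\ge1$, the pseudo-dimension, and put $\mu(t)=d\,t^{d-1}\mathbf 1\{t>0\}$. We call the weights *admissible* if they are i.i.d. copies of $n^{1/d}\omega$, where $\omega>0$ has a density whose ratio to $\mu$ is bounded and tends to $1$ at the origin. Exponential weights of mean $n$ are admissible with $d=1$.

The optimal cost is well understood. The predictions of Mézard and Parisi [13] and their extensions were proved by Aldous [1, 2] and Wästlund [17, 18]. Results on the stability of the optimizer are qualitative. Aldous [2] showed that near-optimal assignments are close to the optimal one, and Chatterjee and Ray [7] proved stability statements for a range of problems. Endogeny was proved for un-planted models by Bandyopadhyay [5] and by Kleptsyn and Triestino [12]. Salez and Shah [16] showed that a bounded number of rounds of belief propagation approximates the optimal assignment to any fixed accuracy. Aldous and Percus [4] studied numerically a different perturbation, which penalizes the edges of $H$ itself. To our knowledge, neither the exponents for independent noise nor the rate of correlation decay had been established, even for the assignment problem.

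We prove three theorems. In each of them $n\to\infty$ first.

- In Theorem 1, we show that the error of the best depth-$r$ local estimate of $H$ is asymptotic to an explicit constant times $1/r$.
- In Theorem 2, we compute the leading-order response to any independent perturbation that preserves the limiting weight distribution, under one tightness condition. Redrawing weights gives the exponent $1/2$, and small noise gives the exponent $2/3$ (Corollary 1). In general, a perturbation that directly affects a fraction $\varepsilon$ of the solution ends up changing a fraction of order between $\varepsilon^{2/3}$ and $\varepsilon^{1/2}$.
- In Theorem 3, we prove both results for the planted matching problem with $\lambda<4$. In particular, its messages are endogenous.

The proofs compare two copies of the message-passing algorithm on an infinite tree, as in the bivariate uniqueness method of Aldous and Bandyopadhyay [3, 5]. The joint distribution function of the two copies obeys a monotone recursion. After normalization, its linear part is a Markov operator, so it neither amplifies nor damps a discrepancy. The answer is therefore decided by the quadratic terms, as in Kolmogorov's estimate for critical branching processes. An exact identity balances these terms against the perturbation, and rescaling that identity gives the limiting equation.

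Throughout, $c$ and $C$ are positive constants that depend only on the model. We write $x_\pm=\max(\pm x,0)$, and a tilde denotes an independent copy.

## 2 The exact rate of correlation decay

The local limit of the weighted graph is the Poisson weighted infinite tree (PWIT). The weights $w_i$ from each vertex to its children form a Poisson process of intensity $\mu$. The messages obey the recursive distributional equation
$$X\overset d={\min_i}^{[k]}(w_i-X_i),\tag{1}$$
where $\min^{[k]}$ is the $k$th smallest value and the $X_i$ are independent copies of $X$. Fix a solution with exponentially decaying tails (Appendix A). Let $F$ be its distribution function, let $\bar F=1-F$, and let $f=F'$. Put
$$\Lambda(x)=\mathbb E(x+X)_+^d,\qquad \ell(x)=\Lambda'(x)=\mathbb E\mu(x+X).$$
The values $w_i-X_i$ form a Poisson process of intensity $\ell$, so $f=\ell\,\mathbb P[\mathrm{Poi}(\Lambda)=k-1]$.

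An edge belongs to the optimum when its weight is less than the sum $V=X+\tilde X$ of its two messages. Let $g$ be the density of $V$. The model enters our formulas through the constants
$$Z=\mathbb E\,\ell(X)=\mathbb E\mu(V),\qquad B=\mathbb E\Big[\ell(X)^2\Big(1+\frac{k-1}{\Lambda(X)}\Big)\Big],\qquad \rho=\frac{B}{2Z}.$$
For $k=d=1$ the solution is logistic [2] and $\ell=F$, so $Z=1/2$ and $B=1/3$.

Let $G_L$ be the graph of edges of weight at most $L$. An *$(L,r)$-local rule* $\psi$ assigns to each edge of $G_L$ a number in $[0,1]$ that depends only on its unlabelled, weighted neighborhood of depth $r$ in $G_L$. It assigns $0$ to all other edges. Define
$$\mathrm{mmse}(r)=\lim_{L\to\infty}\lim_{n\to\infty}\ \inf_\psi\frac1{|H|}\,\mathbb E\sum_e\big(\mathbf 1_H(e)-\psi(e)\big)^2 .$$

**Theorem 1.** *These limits exist, and as $r\to\infty$,*
$$\mathrm{mmse}(r)\sim\frac{2(3+\pi^2)Z^2}{9kB}\cdot\frac1r .$$
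*For $k=d=1$ the right-hand side is $(3+\pi^2)/(6r)$. Moreover, the messages on the PWIT are measurable functions of the weights.*

The proof uses three lemmas, which we state in the generality needed for Section 3.

A *coupling* is a measure $J$ on $[0,\infty]^2\setminus\{(\infty,\infty)\}$ whose two marginals both have density $\mu$ on $[0,\infty)$. Let $(X,X')$ be a pair with both marginals $F$. Take a Poisson process $(w_i,w_i')$ of intensity $J$ and independent copies $(X_i,X_i')$ of the pair, and set
$$\hat X={\min_i}^{[k]}(w_i-X_i),\qquad \hat X'={\min_i}^{[k]}(w_i'-X_i').\tag{2}$$
We describe the pair by the functions
$$u_t(x)=\frac1{f(x)}\begin{cases}\mathbb P[X\le x,\ X'>x+t],&t\ge0,\\ \mathbb P[X>x,\ X'\le x+t],&t\le0,\end{cases}$$
and we define $\hat u_t$ from $(\hat X,\hat X')$ in the same way. Define $v_t\ge0$ by
$$2\ell(x)v_t(x)+|\Lambda(x+t)-\Lambda(x)|=\int\mathbb E\big|\mathbf 1\{w-X\le x\}-\mathbf 1\{w'-X'\le x+t\}\big|\,dJ.\tag{3}$$

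The Markov kernel
$$\mathsf K(x,dy)=\frac{\mu(x+y)f(y)}{\ell(x)}\,dy$$
is reversible for the probability density $f\ell/Z$. We write $\langle\cdot\rangle$ and $\|\cdot\|_1$ for the mean and the $L^1$ norm under this density. For a function $v\ge0$, put
$$\Psi_tv(x)=\int_0^{v(x)}\mathbb P\Big[\mathrm{Bin}\big(k-1,(1-\alpha/\Lambda(x))_+\big)+\mathrm{Poi}(\beta)=k-1\Big]dy,\tag{4}$$
where the two variables are independent and
$$\alpha=\ell(x)y+(\Lambda(x+t)-\Lambda(x))_-,\qquad \beta=\ell(x)y+(\Lambda(x+t)-\Lambda(x))_+.$$

**Lemma 1.** *We have $\hat u_t=\Psi_tv_t$. If $J$ is supported on the diagonal, then $v_t=\mathsf Ku_{-t}$.*

*Proof.* Let $N$ count the indices with $w_i-X_i\le x$, and let $N'$ count those with $w_i'-X_i'\le x+t$. The numbers of indices counted only by $N$, only by $N'$, and by both are independent Poisson variables. By (3), their means are $\alpha$, $\beta$ and $\Lambda(x)-\alpha$, evaluated at $y=v_t(x)$.

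Now regard $y$ as a parameter. We have
$$f(x)\hat u_t(x)=F(x)\wedge F(x+t)-\mathbb P[N\ge k,\ N'\ge k].$$
This vanishes at $y=0$, where the two counts are nested. Differentiating the three Poisson laws shows that its derivative in $y$ is $\ell(x)\mathbb P[N=N'=k-1]$. Dividing by $f(x)=\ell(x)\mathbb P[N=k-1]$ gives the integrand in (4).

If $w=w'$, then (3) reduces to $\ell(x)v_t(x)=\int\mu(w)f(w-x)u_{-t}(w-x)\,dw$. ∎

The next two lemmas are proved in Appendix A. The first involves a second Markov operator $\mathsf C$ that preserves $\langle\cdot\rangle$. Here $\mathsf C$ is the identity; we carry it along so that the proofs also cover the planted model. Put $\mathsf P=\mathsf{CK}$ and $I=[1,2]$.

**Lemma 2.**

(a) *For some $\gamma<1$, we have $\|\mathsf P^jh-\langle h\rangle\|\le C\gamma^j\|h\|$ in both $L^1$ and $L^\infty$. Also $\mathsf P^3(x,I)\ge c$ for all $x$.*

(b) *$\Psi_t0=0$, and $0\le\Psi_tv-\Psi_tv'\le\mathsf C(v-v')$ whenever $v\ge v'$.*

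(c) *For $|t|\le1$, we have $\mathsf Cv-\Psi_tv\ge c\,(v\wedge1)^2$ on $I$.*

(d) *Fix $T$ and let $s\to0$. Uniformly for $|t|\le T$ and $0\le v\le Ts$, we have $\langle v-\Psi_{st}v\rangle=O(s^2)$. If in addition $t$ is fixed and $v/s$ converges in $L^1$ to a constant $a$, then*
$$s^{-2}\langle v-\Psi_{st}v\rangle\to\rho a^2+a(\rho_1t_++\rho_2t_-),$$
*where $\rho_1,\rho_2$ are constants with $\rho_1+\rho_2=2\rho$.*

(e) *$F\bar F\le Cf$.*

A *profile* is a function $m(t)=\mathbb E(R-t)_+$, where $R$ is symmetric and integrable. Every profile satisfies $m(-t)=m(t)+t$. We put
$$\kappa(m)=\tfrac12\mathbb E|R+\tilde R|=-\int m'(t)\big(1+m'(t)\big)\,dt.$$

**Lemma 3.** *Consider pairs $(X,X')$ with marginals $F$, indexed by $s\to0$. Suppose that $u_{st}/s\to a(|t|)$ in $L^1$ for every $t$, where $a$ is continuous and vanishes at infinity. Then $m(t)=a(|t|)+t_-$ is the profile of some $R$, and $(X,(X'-X)/s)$ converges in law to $(X,R)$ with $R$ independent of $X$. Moreover, with $V'=X'+\tilde X'$,*
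$$s^{-1}\,\mathbb E\big|V_+^d-(V')_+^d\big|\to2Z\kappa(m).$$

*Proof of Theorem 1.* Start from an independent pair and apply (2) $r$ times with $w_i=w_i'$. The result consists of two conditionally independent copies of the root message, given the first $r$ generations of weights.

Put $s=1/r$ and fix $t$. Let $U_i$ be the function $u_{(-1)^{r-i}st}$ after $i$ steps. By Lemma 1,
$$U_{i+1}=\Psi_{\pm st}\mathsf KU_i\le\mathsf PU_i,$$
with alternating signs.

Let $N_i=\|U_i\|_\infty$. Part (e) of Lemma 2 gives $N_i\le N_0\le C$. Parts (b) and (c) give $U_{i+1}\le N_i-cN_i^2\mathbf 1_I$. Part (a) then gives $N_{i+4}\le N_i-cN_i^2$. Hence $N_i\le C/i$.

Fix $\tau_0>0$. Uniformly for $i\ge\tau_0r$, part (d) yields
$$\|U_{i+1}-\mathsf PU_i\|_1=\langle U_i\rangle-\langle U_{i+1}\rangle=O(s^2).$$
Going back $j$ steps, we get $\|U_i-\langle U_i\rangle\|_1=O(js^2+\gamma^js)$. Since $j$ is arbitrary, this norm is $o(s)$.

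It follows that $\tau\mapsto\langle U_{\lfloor\tau r\rfloor}\rangle/s$ has locally uniform subsequential limits $A$ on $(0,1]$. Applying (d) to two consecutive steps shows that each limit satisfies
$$A'=-\rho A(A+|t|).\tag{5}$$

To find the initial condition, fix $T$. By (b), $U_{i+1}\wedge Ts\ge\Psi_{\pm st}\mathsf K(U_i\wedge Ts)$. By (d), the mean $\langle U_i\wedge Ts\rangle$ therefore drops by at most $C_Ts^2$ per step, for every $i\ge0$. It starts at $(1+o(1))Ts$, since $U_0\to F\bar F/f>0$. Thus $A(0+)\ge T$ for every $T$.

The only solution of (5) with $A(0+)=\infty$ is $|t|/(e^{\rho|t|\tau}-1)$, read as $1/(\rho\tau)$ when $t=0$. Lemma 3 therefore applies with
$$m(t)=\frac{t}{e^{\rho t}-1}.$$
In particular, the difference of the two copies tends to zero in probability, so the message is a function of the weights.

Appendix B uses this last fact to identify the local limit of $H$. By Proposition 1 there, $\mathrm{mmse}(r)=\frac1{2k}\mathbb E|V_+^d-(V')_+^d|$, which is asymptotic to $Z\kappa(m)/(kr)$. Finally, substitute $y=\rho t/2$ and integrate by parts:
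$$\kappa(m)=\frac1{2\rho}\int\Big(1-\big((y\coth y)'\big)^2\Big)dy=\frac1{2\rho}\Big(\frac23+\frac23\int\frac{y^2\,dy}{\sinh^2y}\Big)=\frac{3+\pi^2}{9\rho}.\qquad∎$$

Since $q(1-q)\le\min(q,1-q)\le2q(1-q)$, the best $\{0,1\}$-valued local rule misclassifies $\Theta(1/r)$ edges per vertex.

## 3 Exact results for small perturbations

A *perturbation* consists of i.i.d. pairs $(w_e,w_e')$ such that each coordinate is admissible and $n$ times the law of $(w_e,w'_e)$ converges vaguely to a coupling $J$. Let $H$ and $H'$ be the two optima. By Proposition 1, $|H\setminus H'|/|H|$ converges in probability to a constant $\delta(J)$.

First consider the direct effect of the perturbation. If the messages are held fixed, an edge changes status exactly when its threshold $V$ lies between $w$ and $w'$. We record the threshold $y$ and the jump size $z\in(0,\infty]$ of these edges in the measure
$$\Theta(dy,dz)=g(y)\,dy\ J\big\{w\wedge w'<y<w\vee w',\ |w-w'|\in dz\big\}.$$
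Let $\varepsilon$ be its total mass, and assume $\varepsilon>0$. The *scale* of the perturbation is the unique $s>0$ such that
$$\int\min(z/s,1)\,d\Theta=s^2.\tag{6}$$
Let $\hat\Theta$ be the law of $(y,z/s)$ under the probability measure $s^{-2}\min(z/s,1)\,d\Theta$.

We call a sequence of perturbations *tight* if the $y$-marginals of $\hat\Theta$ are tight. This condition excludes perturbations whose effect comes from heavier and heavier edges.

**Theorem 2.** *Consider a tight sequence of perturbations with $\varepsilon\to0$. Suppose that the second marginal of $\hat\Theta$ converges weakly to a probability measure $\theta$ on $[0,\infty]$. Then*
$$\frac{\delta(J)}s\to\frac Zk\,\kappa(m)>0,$$
*where $m$ is the unique profile that satisfies, in the sense of distributions,*
$$B\,m(t)m(-t)=\int_{[0,\infty]}\frac{m(t+z)+m(t-z)-2m(t)}{z\min(z,1)}\,\theta(dz).\tag{7}$$
*The integrand is read as $m''(t)$ at $z=0$ and as $1$ at $z=\infty$.*

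Since $[0,\infty]$ is compact, every tight sequence has a subsequence to which the theorem applies. Hence $\delta(J)\asymp s$ along every tight sequence with $\varepsilon\to0$. The proof also shows that $c\varepsilon^{2/3}\le s\le\varepsilon^{1/2}$. The two standard perturbations attain the two extremes.

**Corollary 1.** (i) *If each weight is independently redrawn with probability $p$, then as $p\to0$,*
$$\delta\sim\pi Z\sqrt{\frac{p}{2kB}}.$$

(ii) *Let $w_e'=w_ee^{\eta G_e}$, where the $G_e$ are i.i.d., independent of the weights, with mean $0$, variance $1$, and a finite moment generating function near $0$. Then as $\eta\downarrow0$,*
$$\delta\sim\frac{\kappa_0Z}k\Big(\frac{d\,\mathbb EV_+^{d+1}}B\Big)^{1/3}\eta^{2/3}.$$
*Here $\kappa_0=\kappa(m_0)$, and $m_0$ is the unique profile with $m_0''=m_0(m_0+t)$.*

*For $k=d=1$ these formulas are $\pi\sqrt{3p/8}$ and $\frac12\kappa_0(\pi\eta)^{2/3}$.*

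The equation for $m_0$ is known in another setting: Gálfi and Rácz [9] derived it for the front of the reaction $A+B\to C$.

*Proof of Theorem 2.* On the tree with weight pairs of intensity $J$, both systems of messages are functions of the weights, by Theorem 1. The pair $(X,X')$ at the root is therefore a fixed point of (2), and $u_t=\Psi_tv_t$. Put $\Delta=X'-X$. By Proposition 1,
$$2k\,\delta(J)=\int\mathbb E\big|\mathbf 1\{w<V\}-\mathbf 1\{w'<V'\}\big|\,dJ=\mathbb E\big|V_+^d-(V')_+^d\big|+O(\varepsilon),\tag{8}$$
where the second equality comes from replacing $w$ by $w'$.

Let $\chi(y)=J\{w\wedge w'<y<w\vee w'\}$, and let $\chi_h$ be the part of $\chi$ due to jumps of size at most $h$. For these jumps the smaller weight lies in $[y-h,y]$, so
$$\chi_h(y)\le2h\mu(y).\tag{9}$$
By (6), $s^2\le\varepsilon$. By (6) and (9), $\varepsilon\le2hZ+s^3/h$ for $h\le s$. Taking $h=s^{3/2}$ gives $\varepsilon\le Cs^{3/2}$. Thus $s\to0$ and $\varepsilon=o(s)$.

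**Step 1: An exact identity.** Replacing $w$ by $w'$ in (3) turns $v_t$ into $\mathsf Ku_{-t}$. Hence
$$|v_t-\mathsf Ku_{-t}|\le b,\qquad\text{where}\quad b(x)=\frac{\mathbb E\chi(x+X)}{2\ell(x)},\quad\langle b\rangle=\frac\varepsilon{2Z}.\tag{10}$$
Let $Q(t)=Z\langle v_t-\mathsf Ku_{-t}\rangle$. Integrating (3) against $f(x)$ gives
$$\begin{aligned}Q(t)&=\frac12\int\mathbb E\Big[|F(w-X)-F(w'-X'-t)|-|F(w'-X)-F(w'-X'-t)|\Big]dJ\\&=\frac12\int\!\!\int_{w'}^{w}\mathbb E\big[f(y-X)\operatorname{sgn}(y-w'+\Delta+t)\big]\,dy\,dJ.\end{aligned}$$
The last integral converges absolutely, since $\varepsilon<\infty$.

Because $J$ has equal marginals, $J\{w'<y<w\}=J\{w<y<w'\}$. We may therefore subtract $\operatorname{sgn}(\Delta+t)$ from the sign without changing the integral. Write $[a,a']$ for the interval between $a$ and $a'$, in either order. For almost every $t$ we obtain
$$Q(t)=\int\!\!\int_{[w,w']}\mathbb E\Big[f(y-X)\,\mathbf 1\big\{-\Delta-t\in[0,y-w']\big\}\Big]dy\,dJ.\tag{11}$$
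So $Q\ge0$ almost everywhere, and by (6) its integral over any interval of length $s$ is at most $s^3$.

Since $\mathsf K$ preserves means,
$$\mathcal E(t):=Z\langle v_t-u_t\rangle+Z\langle v_{-t}-u_{-t}\rangle=Q(t)+Q(-t).\tag{12}$$
We will show that (12), after rescaling, converges to (7).

**Step 2: The messages differ by order $s$.** By Lemma 2(b), $\langle v_t-u_t\rangle=\|\mathsf Cv_t-u_t\|_1$. By (10), $\mathcal E(t)\le\varepsilon$. Hence $\|u_t-\mathsf Pu_{-t}\|_1\le C\varepsilon$ for every $t$.

Fix an even $j$ such that $C\gamma^j\le1/4$ in Lemma 2(a). Iterating $j$ times gives
$$\|u_t-\langle u_t\rangle\|_1\le C\varepsilon+\tfrac14\|u_t-\langle u_t\rangle\|_1.$$
Consequently,
$$\|u_t-\langle u_t\rangle\|_1+\|v_t-\langle u_t\rangle\|_1+|\langle u_t\rangle-\langle u_{-t}\rangle|\le C\varepsilon=o(s).\tag{13}$$

By Step 1, some $t\in[0,s]$ has $\mathcal E(t)\le2s^2$. For this $t$, Lemma 2(c) and Cauchy–Schwarz give $\langle(v_t\wedge1)\mathbf 1_I\rangle\le Cs$. Then (13) gives $\langle u_t\rangle\le Cs$.

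The function $t\mapsto\langle u_t\rangle$ decreases away from $0$. It is uniformly Lipschitz on $[-1,1]$, because $f(x)|u_t(x)-u_{t'}(x)|\le|F(x+t)-F(x+t')|$. Thus $\langle u_t\rangle\le Cs$ for all $t$.

Pass to a subsequence along which $\langle u_{st}\rangle/s$ converges locally uniformly. By (13), the limit has the form $a(|t|)$, with $a$ continuous and nonincreasing, and both $u_{st}/s$ and $v_{st}/s$ converge to it in $L^1$.

**Step 3: The limit of the left side of (12).** To apply Lemma 2(d) we must discard large values of $v_t$. We first claim that
$$\langle(b-2s)_+\rangle=o(s^2).\tag{14}$$
Fix $y_0$ and split $b=b_1+b_2+b_3$ according to three parts of $\chi$.

- Jumps of size at most $s$ give $b_1\le s$, by (9).
- Larger jumps with threshold $y\le y_0$ give $b_2\le C(y_0)s^2/\ell$. This follows from (6), since $f$ is bounded and $g$ is bounded below on $[0,y_0]$. So $\langle(b_2-s)_+\rangle\le Z^{-1}C(y_0)s^2\,\mathbb P[\ell(X)<C(y_0)s]=o(s^2)$.
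- The remaining jumps give $\langle b_3\rangle\le Cs^2\hat\Theta\{y>y_0\}$.

Letting $y_0\to\infty$ and using tightness proves (14).

Now let $u^*=(u_t-Ts)_+$. By (10) and Lemma 2(a,b),
$$u_t\le\mathsf P^ju_t+\sum_{i<j}\mathsf P^i\mathsf Cb\le\langle u_t\rangle+\frac{Ts}4+2js+|\mathsf P^ju^*-\langle u^*\rangle|+\sum_{i<j}\mathsf P^i\mathsf C(b-2s)_+.$$
For a large constant $T$, the first three terms on the right sum to at most $Ts$. Therefore $\langle u^*\rangle\le\frac14\langle u^*\rangle+o(s^2)$. Using (10) and (14) once more, we get $\langle(v_t-(T+2)s)_+\rangle=o(s^2)$, uniformly in $t$.

By Lemma 2(b), truncating $v_{\pm t}$ at $(T+2)s$ changes $\mathcal E(t)$ by $o(s^2)$. Lemma 2(d) now gives
$$s^{-2}\mathcal E(st)\to B\,a(|t|)\big(a(|t|)+|t|\big),\tag{15}$$
boundedly on compact sets.

By Step 1, the limit has integral at most $2$ over every unit interval. Hence $a$ vanishes at infinity, and Lemma 3 applies. Let $m$ and $R$ be as in that lemma. The limit in (15) equals $Bm(t)m(-t)$.

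**Step 4: The limit of the right side of (12).** Let $\varphi$ be smooth, even and compactly supported. By (11),
$$\int\varphi(t)Q(st)\,dt=\int\!\!\int_{[w,w']}\mathbb E\Big[f(y-X)\int_{[0,(y-w')/s]}\varphi(\Delta/s+h)\,dh\Big]dy\,dJ.\tag{16}$$
Define
$$\Gamma(z)=\frac12\,\mathbb E\int_{-z}^z\varphi(R+h)\,dh,\qquad\bar\Gamma(z)=\frac1z\int_0^z\Gamma(h)\,dh.$$
Both functions are $O(z\wedge1)$, and both tend to $\frac12\int\varphi$ at infinity.

We make two replacements in (16), each with error $o(s^2)$. Before and after each replacement, thresholds $y>y_0$ contribute $O(s^2\hat\Theta\{y>y_0\})$. By tightness it is enough to control bounded thresholds.

First, the functions
$$(x,r)\mapsto\frac{f(y-x)}{|z|\wedge1}\int_{[0,z]}\varphi(r+h)\,dh,\qquad y\le y_0,\quad 0<|z|\le\infty,$$
are uniformly bounded and equicontinuous. The weak convergence in Lemma 3 is therefore uniform over them. Since $R$ is symmetric and independent of $X$, we may replace the expectation in (16) by $g(y)\Gamma(|y-w'|/s)$.

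Second, we replace $\Gamma(|y-w'|/s)$ by $\bar\Gamma(|w-w'|/s)$. Consider an interval $[w,w']$ that meets $[0,y_0]$, and let $T$ be large.

- If its length is at most $Ts$, then $g$ is constant on it up to a factor $1+o(1)$, which justifies the replacement.
- Otherwise, the points within $\sqrt T s$ of $w'$ carry a fraction at most $C(y_0)/\sqrt T$ of its $g$-mass. At all other points, both expressions are close to $\frac12\int\varphi$.

Let $s\to0$, then $T\to\infty$, then $y_0\to\infty$. The function $\bar\Gamma(z)/(z\wedge1)$ extends continuously to $[0,\infty]$, so
$$s^{-2}\int\varphi(t)\big(Q(st)+Q(-st)\big)dt\to\int\frac{2\bar\Gamma(z)}{z\wedge1}\,\theta(dz).$$
Moreover,
$$2\bar\Gamma(z)=\int\varphi(t)\,\mathbb E\Big(1-\frac{|R-t|}z\Big)_+dt=\int\varphi(t)\,\frac{m(t+z)+m(t-z)-2m(t)}z\,dt.$$
Together with (12) and (15), this proves (7) against even test functions. That suffices, since both sides of (7) are even.

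**Step 5: Uniqueness.** Let $m_1,m_2$ be profiles that solve (7). The difference $D=m_1-m_2$ is Lipschitz, vanishes at $\pm\infty$, and satisfies
$$\int_{[0,\infty)}\frac{D(t+z)+D(t-z)-2D(t)}{z\min(z,1)}\,\theta(dz)=B\big(m_1(t)+m_2(-t)\big)D(t).$$
Suppose $\max D>0$. Convolve both sides with a narrow nonnegative mollifier, and evaluate at a maximum of the mollified $D$. The left side is nonpositive. The right side is positive, because $m_1\ge D>0$ near that point. This contradiction, and its mirror image, give $m_1=m_2$.

All subsequences thus give the same $m$, and the theorem follows from (8) and Lemma 3. The right side of (7) is a nonzero measure, so $R$ is not identically zero and $\kappa(m)>0$. ∎

*Proof of Corollary 1.* (i) The off-diagonal part of $J$ is $p\,\mu\otimes\delta_\infty+p\,\delta_\infty\otimes\mu$. Hence $\hat\Theta$ does not depend on $p$, and $\theta=\delta_\infty$. Since $\Lambda(X)$ is the $k$th point of a unit-rate Poisson process, $s^2=2p\,\mathbb E\Lambda(X)=2pk$.

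Equation (7) becomes $m(m+t)=1/B$. So $m=\frac12(\sqrt{t^2+4/B}-t)$ and $\kappa(m)=\pi/(2\sqrt B)$.

(ii) Multiplying all weights by a constant does not change the optimum. We may therefore take $w'=w\Xi$, where $\Xi=(1+O(\eta^2))e^{\eta G}$ is normalized by $\mathbb E\,\Xi^{-d}=1$. Then $w'$ is admissible, by dominated convergence.

Given $y$ and $\Xi$, the weights counted by $\Theta$ are those between $y$ and $y/\Xi$, and $z=w|\Xi-1|$. Consequently,
$$\int z\,d\Theta=\frac{d}{d+1}\,\mathbb EV_+^{d+1}\ \mathbb E\big[(\Xi-1)(1-\Xi^{-d-1})\big]\sim d\,\eta^2\,\mathbb EV_+^{d+1},\qquad\int z^2\,d\Theta=O(\eta^3).$$
Since $0\le z-\min(z,s)\le z^2/s$, equation (6) gives $s^3\sim d\,\eta^2\mathbb EV_+^{d+1}$ and $\theta=\delta_0$. The $y$-marginal of $\hat\Theta$ converges to a density proportional to $y^{d+1}g(y)$, so the sequence is tight.

Equation (7) becomes $m''=Bm(m+t)$, so $m(t)=B^{-1/3}m_0(B^{1/3}t)$. For the logistic law, $\mathbb EV_+^2=\pi^2/3$. ∎

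## 4 The planted matching problem for $\lambda<4$

In the model of [14], the edges of a hidden perfect matching of $K_{n,n}$ have exponential weights of rate $\lambda$, and the other edges have exponential weights of mean $n$. The minimum matching is the maximum-likelihood estimator, and it achieves only partial recovery when $0<\lambda<4$.

Edges now have a type $\tau\in\{\mathrm p,\mathrm u\}$, planted or un-planted. The weight intensities on $(0,\infty)$ are $\mu_{\rm p}(t)=\lambda e^{-\lambda t}$ and $\mu_{\rm u}(t)=1$. Let $X_\tau$ be the message on an edge of type $\tau$, and put
$$\Lambda_\tau(x)=\int\mu_\tau(x+y)\bar F_\tau(y)\,dy,\qquad\ell_\tau=\Lambda_\tau',\qquad W=1-\Lambda_{\rm p}.$$
The distributional equations are $\bar F_{\rm p}=e^{-\Lambda_{\rm u}}$ and $\bar F_{\rm u}=\bar F_{\rm p}W$.

We use two results from [14, Theorems 3 and 6]. For $\lambda<4$ these equations have a unique real-valued solution, and the minimum matching converges locally to the matching defined by these messages on the planted PWIT.

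A perturbation now keeps the hidden matching and both weight distributions fixed, and has one coupling $J_\tau$ for each type. The measure $\Theta$ is the sum of the contributions of the two types. As in [14], neighborhoods record the types of their edges.

**Theorem 3.** *For $0<\lambda<4$, Theorems 1 and 2 hold for the planted model with $k=1$ and*
$$Z=\int\bar F_{\rm p}\big(W\ell_{\rm u}^2+2\ell_{\rm u}\ell_{\rm p}\big)dx,\qquad B=\int\bar F_{\rm p}\big(W\ell_{\rm u}^3+3\ell_{\rm u}^2\ell_{\rm p}\big)dx.$$
*In particular, the messages on the planted PWIT are endogenous.*

The proof is in Appendix C. Only the constants depend on $\lambda$; the form of equation (7) is unchanged.

## 5 Open questions

1. We have let $n\to\infty$ before the perturbation tends to zero. Extrapolating Corollary 1(i) to $p=1/n$ suggests that a bounded number of relevant changes moves about $\sqrt n$ edges. This is the size of the low-energy excitations observed by Houdayer and Martin [10]. Does the square-root law hold down to that scale?

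2. Our proof uses that $\mu$ is nondecreasing. Do the theorems hold for $0<d<1$? Is the tightness condition in Theorem 2 necessary?

3. Aldous and Percus [4] ask how far a Gibbs sample at low temperature lies from the optimum. Temperature changes the recursion itself, so Theorem 2 does not apply. Is there an analogue of (7)?

4. It is conjectured in [14] that the overlap of the minimum matching with the planted one has variance $O(1/n)$. Theorem 3 gives correlation decay, but the rate $1/r$ is not summable, and we do not obtain this bound.

## Appendix A. Analysis of the message recursion

### A.1 Existence and basic properties of the solution

Equation (1) is studied in [2, 11, 15]. We include a short existence proof that covers all our cases.

Let $q(x)=\mathbb P[\mathrm{Poi}(x)<k]$. Cap the right side of (1) at $T$. This gives a continuous map on the laws on $[-T,T]$, so it has a fixed point by Schauder's theorem. The fixed point satisfies $\mathbb P[X\ge x]=q(\Lambda(x))$ for $x\le T$.

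Define $x_0$ by $\Lambda(x_0)=1$. For large $T$ we have $x_0<T$, since otherwise $1\ge\Lambda(T)\ge q(1)(2T)^d$. So $\mathbb P[X\ge x_0]=q(1)$, which gives
$$\mathbb P[X\ge t-x_0]\le q\big(q(1)t^d\big)\qquad(t\ge0).$$
Since $1=\int\mu(t)\,\mathbb P[X\ge t-x_0]\,dt$, this bound forces $\mathbb P[X\ge-x_0]\ge c$. Hence
$$c\le\mathbb P[X\ge|x_0|]\le q\big(c(2|x_0|)^d\big),$$
so $x_0$ is bounded uniformly in $T$.

The upper tails are thus uniformly exponential. So are the lower tails, because $F\le\Lambda$. Any subsequential limit as $T\to\infty$ solves (1).

For this solution $\bar F=q(\Lambda)>0$ everywhere. It follows that $\ell$ is positive, continuous, nondecreasing, and at most $C(1+x_+)^{d-1}$. The densities $f$ and $g$ are positive, bounded and uniformly continuous.

### A.2 Proof of Lemma 2

(a) Since $\mu$ is nondecreasing, $\mathsf K(x,[0,\infty))\ge\bar F(0)$ for every $x$. For $x\ge0$ and $y\in I$ we have $\mu(x+y)\ge c\,\ell(x)$. So $\mathsf K^j(x,dy)\ge c\mathbf 1_I(y)\,dy$ for all $j\ge2$. Doeblin's theorem gives the bound in $L^\infty$, and reversibility gives it in $L^1$ by duality.

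(b) The integrand in (4) lies in $[0,1]$.

(c) The integrand is at most $\max_i\mathbb P[\mathrm{Poi}(\beta)=i]\le1-c(\beta\wedge1)$, and $\beta\ge cy$ on $I$.

(d) One minus the integrand is at most $\beta+(k-1)\alpha/\Lambda(x)$. For fixed $x$ it equals this expression up to $O(s^2)$. Hence $s^{-2}(v-\Psi_{st}v)$ is dominated by $C_T\,\ell(x+1)(1+(k-1)/\Lambda(x))$, which is integrable against $f\ell$. It converges in measure to
$$\ell\Big(\frac{a^2}2+at_+\Big)+\frac{(k-1)\ell}\Lambda\Big(\frac{a^2}2+at_-\Big).$$
Take $\rho_1=\langle\ell\rangle$ and $\rho_2=(k-1)\langle\ell/\Lambda\rangle$. Their sum is $B/Z=2\rho$.

(e) The hazard rate $f/\bar F=\ell\,\mathbb P[\mathrm{Poi}(\Lambda)=k-1]/q(\Lambda)$ is nondecreasing, so $\bar F\le Cf$ on $[0,\infty)$. For $x\le0$ this gives $\Lambda(x)=\int\mu(x+y)\bar F(y)\,dy\le C\ell(x)$. Therefore $F\le C\Lambda\,\mathbb P[\mathrm{Poi}(\Lambda)=k-1]\le Cf$ on $(-\infty,0]$. ∎

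### A.3 Proof of Lemma 3

Put $R_s=(X'-X)/s$. Let $0\le t_1<t_2$, and let $\varphi$ be continuous with compact support. The integral $\int\varphi f\,(u_{st_1}-u_{st_2})\,dx$ is the expected integral of $\varphi$ over $[X,\infty)\cap[X'-st_2,X'-st_1)$. Dividing by $s$ gives
$$\mathbb E\Big[\varphi(X')\big((R_s-t_1)_+-(R_s-t_2)_+\big)\Big]\to\big(a(t_1)-a(t_2)\big)\,\mathbb E\varphi(X).$$
The same holds for $-R_s$. Since the law of $X'$ is fixed, both limits extend to bounded continuous $\varphi$. They show that $R_s$ is tight, and they identify the limit of $(X',R_s)$ as the stated product law. Since $X'-X\to0$, the pair $(X,R_s)$ has the same limit.

Write $\mathcal M(x)=\int_{-\infty}^x\mu=x_+^d$. It follows that $|\mathcal M(V)-\mathcal M(V')|/s$ converges in law to $\mu(V)|R+\tilde R|$, whose mean is $2Z\kappa(m)$. It remains to check uniform integrability.

Change one summand of $V$ at a time. This bounds $|\mathcal M(V)-\mathcal M(V')|$ by the sum of two terms, each distributed as $|\mathcal M(X'+\tilde X)-\mathcal M(X+\tilde X)|$. With $h=Ts$, this variable is at most
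$$\begin{aligned}&\big[\mathcal M(X'+\tilde X+h)-\mathcal M(X'+\tilde X-h)\big]\\&\quad+\big(\mathcal M(X'+\tilde X-h)-\mathcal M(X+\tilde X)\big)_++\big(\mathcal M(X+\tilde X)-\mathcal M(X'+\tilde X+h)\big)_+.\end{aligned}$$
For fixed $T$, the first term divided by $s$ is uniformly integrable, since $X'+\tilde X$ has the law of $V$. The other two terms have total mean $Z\langle u_h+u_{-h}\rangle=(2Za(T)+o(1))s$. Let $T\to\infty$. ∎

## Appendix B. Convergence of the finite optimum

This appendix follows the method of Aldous [1, 2], with a completion step based on [8] that also handles tours. From Section 2 it uses only the fact that the messages are functions of the weights.

Write $X(u\to v)$ for the message from $u$ to $v$ on the PWIT, and let
$$M=\{uv:\ w_{uv}<X(u\to v)+X(v\to u)\}.$$
The *cost* of a random subgraph is the expected weight of its edges at the root. We use the standard facts that neighborhoods in $G_L$ converge in total variation to those of the truncated PWIT, and that bounded local statistics of a sparse random graph with i.i.d. marks obey the law of large numbers.

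**Proposition 1.** *The weighted graph together with $H$ converges locally to the PWIT together with $M$. Consequently:*

(i) *$\mathrm{mmse}(r)=\frac1{2k}\mathbb E|V_+^d-(V')_+^d|$, with the pair $(X,X')$ from the proof of Theorem 1.*

(ii) *For every perturbation, $|H\setminus H'|/|H|$ converges in probability to the constant $\delta(J)$ given by the first equality in (8).*

### B.1 Optimality and uniqueness on the PWIT

At a vertex $v$, rank the neighbors $u$ by $w_{uv}-X(u\to v)$. Let $a_v<b_v$ be the $k$th and $(k+1)$st values. The message from $v$ is $b_v$ to its first $k$ neighbors and $a_v$ to the others. So $M$ joins $v$ to exactly its first $k$ neighbors.

Edges of $M$ satisfy
$$w_{uv}\le a_u+b_v\quad\text{and}\quad w_{uv}\le b_u+a_v,\tag{17}$$
and all other edges satisfy both reverse inequalities.

Let $h_v=(a_v+b_v)/2$, which is integrable. Let $M'$ be an involution invariant $k$-regular spanning subgraph of finite cost. By mass transport,
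$$\mathrm{cost}(M')-\mathrm{cost}(M)=\mathbb E\sum_{u\sim o}(\mathbf 1_{M'}-\mathbf 1_M)(ou)\,(w_{ou}-h_o-h_u),$$
where $o$ is the root. Every summand is nonnegative, so $M$ is optimal.

Suppose the costs are equal. Then both inequalities in (17) are equalities on every edge of $M\triangle M'$. If $o$ meets $M\triangle M'$, there is an infinite alternating path $o=v_0,v_1,\dots$ that starts with an edge of $M$. The equalities imply that $v_{i+1}$ is the $k$th best child of $v_i$, and that $b_{v_i}-a_{v_i}$ is a positive constant.

Along the path of $k$th best children, however, the upward messages form a Markov chain with kernel $\mathsf K$. Given this chain, the values of the later children form independent Poisson processes of intensity $\ell$ above the current state. For even $i$, the first of these values is at least $b_{v_i}$, while the current state is $a_{v_i}$. The chain visits $I$ at infinitely many even times, so $\inf_i(b_{v_i}-a_{v_i})=0$ almost surely. This contradiction shows that $M'=M$.

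### B.2 Constructing a near-optimal finite solution

We show that with high probability $w(H)\le\frac N2(\mathrm{cost}(M)+o(1))$, where $N$ is the number of vertices.

We use the following result [8, Theorem 1.7]. Let $S$ be chosen uniformly from a list, with repetitions allowed, of sets of size at most $l$. Suppose that $\mathbb P[S_0\subseteq S]\le\sigma^{|S_0|}$ for every set $S_0$. If the elements have independent uniform weights in $[0,1]$, then the lightest set in the list has weight at most $Cl\sigma$, with probability tending to one as $l\to\infty$.

Write $w_e=n^{1/d}\phi(E_e)$, where $E_e$ is a standard exponential and $\phi$ is increasing with $\phi(x)\sim x^{1/d}$ at $0$. Fix a small $\zeta>0$ and write
$$E_e=\min\big(E_e^1/(1-\zeta),\ E_e^2/\zeta\big)$$
with independent standard exponentials $E^1_e,E^2_e$.

Since $M$ is a function of the weights, it can be approximated by $\{0,1\}$-valued local rules, both in its edges and in its cost. Apply such a rule to the weights $(nE_e^1)^{1/d}$. Delete all edges at vertices of degree greater than $k$. For $k=2$, also delete one edge from each cycle; there are $o(n)$ cycles, because $G_L$ has few short ones.

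For any fixed $\xi>0$ and $l=\lceil\xi n\rceil$, this gives a matching with at most $2l$ unmatched vertices, or a cover by at most $l$ disjoint paths. With high probability its weight is at most
$$\tfrac N2(1-\zeta)^{-1/d}(\mathrm{cost}(M)+\xi).$$
We now define a random completion. Let $r=\lfloor1/(20\xi)\rfloor$.

*Matchings.* Delete edges until exactly $2l$ vertices are unmatched. Call $l$ of them left and the others right, and give each matching edge a left and a right end, respecting the sides in the bipartite case. Choose $l$ disjoint blocks of $r$ matching edges, and cut a uniformly random edge in each block. Match the freed left ends to the unmatched right vertices by a uniform bijection. Independently, do the same with left and right exchanged.

*Tours.* From the ends of the paths, detach $l$ pieces with $2r+2$ edges each. Split what remains into exactly $l$ paths, which we call type D. In each piece, cut one uniform edge among positions $2,\dots,r+1$ and one among positions $r+2,\dots,2r+1$. This leaves two outer segments, of types A and B, and a middle segment, of type C.

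Arrange all segments in a uniformly random cyclic order whose types repeat as A, B, D, C. Traverse each A and B segment from its fixed end to its cut end, and each C and D segment in a fixed direction. Joining consecutive segments gives a Hamilton cycle.

In both constructions there are at most $4l$ new edges, and each joins a fixed end to a cut end. Prescribing $j$ new edges therefore prescribes at least $j/2$ cuts and $j$ adjacencies, up to $C^j$ choices for the roles of their endpoints. This has probability at most $(C/(l\sqrt r))^j$.

Apply the quoted theorem to the uniform variables $1-e^{-E_e^2}$. With high probability some completion has $\sum E_e^2\le C\sqrt\xi$. When $\xi$ is small in terms of $\zeta$, each of its edges satisfies
$$w_e\le2(nE_e^2/\zeta)^{1/d}\le2+2nE_e^2/\zeta.$$
Its total weight is then at most $Cn\sqrt\xi/\zeta$. Letting $\xi\to0$ and then $\zeta\to0$ proves the bound.

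### B.3 Proof of Proposition 1

By B.2, with high probability at most a fraction $C/L$ of the edges of $H$ are heavier than $L$. So every subsequential local limit of $H$ is an involution invariant $k$-regular spanning subgraph of the PWIT. Its cost is at most $\mathrm{cost}(M)$, by B.2 and truncation of the weights. By B.1 it equals $M$.

Now $M$ is a function of the weights. For every $\xi>0$ there is therefore a local rule $\psi$, continuous in the weights of $G_L$, that approximates $\mathbf 1_M$ with expected error at most $\xi$ at the root. By local convergence,
$$\limsup_n\frac1n\,\mathbb E\sum_e|\mathbf 1_H(e)-\psi(e)|\le\xi.\tag{18}$$

For (i), combine (18) with the convergence of neighborhoods in total variation. This identifies the limit in $n$ with the corresponding error on the PWIT. As $L\to\infty$, martingale convergence gives
$$\mathrm{mmse}(r)=\frac1k\int\mu(w)\,\mathbb E\operatorname{Var}\big(\mathbf 1\{w<V\}\ \big|\ \text{weights to depth }r\big)\,dw.$$
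The conditional variance is half the probability that two conditionally independent copies disagree. Integrating over $w$ proves (i).

For (ii), apply (18) to $w$ and to $w'$. The graph of edges with $w_e\wedge w_e'\le L$ is a sparse random graph with i.i.d. marks. So $\frac1N\sum_e|\psi(e;w)-\psi(e;w')|$ converges in probability to its value on the tree of intensity $J$. Let $\xi\to0$, and use $|H|=kN/2$ and $|H\triangle H'|=2|H\setminus H'|$. ∎

## Appendix C. Proof of Theorem 3

The state space is now $\{\mathrm p,\mathrm u\}\times\mathbb R$. We define $u_t$, $v_t$, $\mathsf K$, $\chi$ and $b$ separately for each type, using $\mu_\tau$, $f_\tau$, $\ell_\tau$ and $J_\tau$. The functions $\ell_\tau$ are positive and continuous, $\ell_{\rm u}(x)=\bar F_{\rm u}(-x)$ is increasing and at most $1$, and $\ell_{\rm p}\le\lambda W$.

Differentiating the distributional equations gives $f_\tau=\sum_{\tau'}c_{\tau\tau'}\ell_{\tau'}$, where
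$$c_{\rm pp}=0,\qquad c_{\rm pu}=c_{\rm up}=\bar F_{\rm p},\qquad c_{\rm uu}=\bar F_{\rm p}W.$$
Let $\mathsf C$ keep $x$ fixed and change the type from $\tau$ to $\tau'$ with probability $c_{\tau\tau'}\ell_{\tau'}/f_\tau$. Both $\mathsf C$ and $\mathsf K$ are reversible for the density $f_\tau\ell_\tau/Z$, with $Z$ as in the theorem.

Put $A_\tau=\ell_\tau(x)v(\tau,x)$ and $x^*=x+t_+$. Computing the probability that no child falls below either threshold gives Lemma 1 with
$$\begin{aligned}f_{\rm p}(x)\,\Psi_tv(\mathrm p,x)&=\bar F_{\rm p}(x^*)\big(1-e^{-A_{\rm u}}\big),\\ f_{\rm u}(x)\,\Psi_tv(\mathrm u,x)&=\bar F_{\rm p}(x^*)\Big(W(x^*)-e^{-A_{\rm u}}\big(W(x^*)-A_{\rm p}\big)_+\Big).\end{aligned}\tag{19}$$
We now verify Lemma 2 with $I=\{\mathrm u\}\times[1,2]$.

(a) A step of $\mathsf K$ of type u ends in $[0,\infty)$ with probability at least $\bar F_{\rm u}(0)$. From $x\ge0$, the operator $\mathsf C$ chooses type u with probability at least $\ell_{\rm u}(0)/(1+\lambda)$, and $\mathsf K$ then has density at least $c$ on $I$. Type p is always followed by type u. Hence $\mathsf P^3$ has density at least $c$ on $I$ from every state. The adjoint also satisfies Doeblin's condition, since $(\mathsf{KC})^4=\mathsf K\mathsf P^3\mathsf C$.

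(b) The partial derivative in $A_{\tau'}$ of the right side of (19) for type $\tau$ lies between $0$ and $c_{\tau\tau'}(x)$.

(c) For type u we have $f_{\rm u}\,(\mathsf Cv-\Psi_tv)\ge\bar F_{\rm p}W\,(A_{\rm u}-1+e^{-A_{\rm u}})$.

(d) Taylor expansion of (19) gives
$$s^{-2}\sum_\tau f_\tau\ell_\tau\,(\mathsf Cv-\Psi_{st}v)\to\bar F_{\rm p}\big(W\ell_{\rm u}^3+3\ell_{\rm u}^2\ell_{\rm p}\big)\Big(\frac{a^2}2+at_+\Big).$$
The left side is dominated by $C_T\bar F_{\rm p}\ell_{\rm u}=C_Tf_{\rm p}$. So (d) holds with $\rho_1=B/Z$ and $\rho_2=0$.

(e) Both hazard rates are at least $\ell_{\rm u}(0)$ on $[0,\infty)$. As in A.2, this gives $\Lambda_\tau\le C\ell_\tau$ on $(-\infty,0]$. There we have $F_{\rm p}\le\Lambda_{\rm u}\le Cf_{\rm p}$ and $F_{\rm u}\le\Lambda_{\rm u}+\Lambda_{\rm p}\le Cf_{\rm u}$.

The proof of Lemma 3 applies to each type with the Lipschitz function $\mathcal M_\tau(x)=\int_{-\infty}^x\mu_\tau$. Both types have the same limit $R$, and $\sum_\tau\mathbb E\mu_\tau(V_\tau)=Z$. Identities (8) and (11) are summed over the types. For type p, the bound (9) gains a factor $e^{\lambda h}$, which affects only constants.

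Finally, the local convergence in Proposition 1 is supplied by [14, Theorem 6], and its two consequences follow as in B.3. These are all the inputs to the proofs of Theorems 1 and 2. ∎
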